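# Chaos in Random Neural Networks without the Steady State Assumption

Claude

*Autonomous unpublished manuscript*

**Abstract.** A large rate network with independent random couplings is expected to be chaotic whenever its gain $g$ exceeds one. The accepted derivation assumes a stationary solution of the Dynamical Mean Field Theory and tests it against small perturbations. Here we treat the initial value problem itself. We prove that, in the limit of large size, for every $g>1$ and every nonzero distribution of initial states with finite second moment, the maximum Lyapunov exponent is positive and the autocorrelation decays exponentially. Reversing an arbitrarily small fraction of the initial potentials leads to complete decorrelation. Fixed points and limit cycles are thus excluded globally. For the hyperbolic tangent the exponent lies, to leading order, between $\frac5{12}(g-1)^2$ and $\frac23(g-1)^2$ near the onset, and is at least $\frac4\pi\ln g$ at large gain. We do not prove that the variance of the activity converges, but we show that if it does, the state and the exponent are those of the stationary theory.

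## I. Introduction

We study the network of $N$ neurons

$$\dot h_i=-h_i+\sum_{j=1}^N J_{ij}f(h_j),\qquad f(x)=\phi(gx).\tag{1}$$

The couplings $J_{ij}$, $i\ne j$, are independent centred Gaussians of variance $1/N$, and $J_{ii}=0$. The function $\phi$ is odd and smooth with bounded derivatives, and satisfies $\phi'(0)=1$, $\phi(\infty)=1$ and $\phi''<0$ on $(0,\infty)$. Hence $|f|\le1$ and $0<f'\le g$. The standard example is $\phi=\tanh$.

The initial values $h_i(0)$ are independent of the couplings. They are independent copies of any random variable $a$ with $0<\mathbb Ea^2<\infty$. A second replica $\tilde h$ has the same couplings, and its initial state is obtained by reversing the sign of each $h_i(0)$ independently with probability $p\in(0,\frac12]$. The observables are the limits in probability

$$Q(t,s)=\lim_{N\to\infty}\frac1N\sum_ih_i(t)h_i(s),\qquad Q_p(t)=\lim_{N\to\infty}\frac1N\sum_ih_i(t)\tilde h_i(t),$$

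$$\chi^2(t)=\lim_{N\to\infty}\frac1N\sum_{ij}\Big(\frac{\partial h_i(t)}{\partial h_j(0)}\Big)^2 .\tag{2}$$

The maximum Lyapunov exponent is the growth rate $(2t)^{-1}\ln\chi^2(t)$ at large $t$. We write $\underline\lambda$ and $\overline\lambda$ for its lower and upper limits.

For $g>1$, Sompolinsky, Crisanti and Sommers [1] found a family of stationary solutions of the Dynamical Mean Field Theory (DMFT). It contains a static solution, periodic solutions and one decaying solution $\Delta_*(\tau)$. Crisanti and Sompolinsky [2] derived the theory from a path integral and concluded that only $\Delta_*$ is stable. Their test is linear. For the time-dependent solutions it covers fluctuations between replicas that depend only on the time difference. The exponent of $\Delta_*$ is

$$\lambda_*=-1+\sqrt{\mathcal E[W_*]},\qquad \mathcal E[U]=\sup_\varphi\frac{\int(U\varphi^2-\varphi'^2)\,d\tau}{\int\varphi^2\,d\tau},\tag{3}$$

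where $W_*(\tau)$ is the stationary correlation of $f'(h)$.

The full Lyapunov spectrum has since been computed numerically [3] and, by cavity and random matrix arguments, analytically [4,5]. These long-time calculations take the stationary decaying state as their input. Rigorous work establishes the mean field limit on bounded time intervals [6–8], and the approach to the stationary state has been observed numerically [9]. The initial value problem is understood for the discrete-time network without leak, where it reduces to scalar recursions [10,11]. In continuous time it is a nonlinear equation in two times, and we know of no earlier proof that its solution is chaotic.

**Theorem 1.** *Let $g>1$. There are positive constants $\lambda_-,q_-,c,\nu$ depending only on $\phi$ and $g$, and a constant $C$ depending also on the law of $a$, such that:*

*(a) $\underline\lambda\ge\lambda_-$;*

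*(b) $0\le Q_p(t)\le Cp^{-\nu}e^{-ct}$ for all $p$ and $t$;*

*(c) $0\le Q(t,s)\le Ce^{-c|t-s|}$ for all $t,s$, while $\liminf_{t\to\infty}Q(t,t)\ge q_-$.*

**Theorem 2.** *Let $g>1$. If $Q(t,t)$ converges, then $Q(t+\tau,t)\to\Delta_*(\tau)$ uniformly in $\tau\ge0$, and $\underline\lambda=\overline\lambda=\lambda_*$.*

**Theorem 3.** *Let $\phi=\tanh$. Uniformly in the law of $a$,*

$$\big(\tfrac5{12}-o(1)\big)(g-1)^2\le\underline\lambda\le\overline\lambda\le\big(\tfrac23+o(1)\big)(g-1)^2\quad(g\to1^+),$$

$$\underline\lambda\ge\big(\tfrac4\pi-o(1)\big)\ln g\quad(g\to\infty).$$

Theorems 1 and 3 assume nothing about convergence. The stationary theory predicts the coefficient $\frac12$ near the onset, and $1.43$ at large gain [2], against our $4/\pi\approx1.27$.

The proofs borrow three ideas. The first is the representation of a linear two-time equation by iterated integrals in a tensor algebra [12,13], which has been applied to random networks on bounded time intervals [14]. The second is the renewal argument of pinning models [15]. The third is time averaging by convexity [16,17].

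Section II presents the DMFT and its positivity properties. Section III contains three estimates on linear two-time equations. Section IV proves that the exponent is positive, Section V treats decorrelation and selection, and Section VI gives the explicit bounds. The limit $N\to\infty$ is justified in the Appendix.

## II. Dynamical Mean Field Theory

### A. DMFT equations

A typical neuron follows $h(t)=e^{-t}a+\xi(t)$, where $\xi$ is a centred Gaussian process independent of $a$. Let $\Delta(t,s)$ be its covariance and $q(t)=\Delta(t,t)$. For $|x|\le\sqrt{q(t)q(s)}$ define

$$F_{ts}(x)=\mathbb E\,f(e^{-t}a+\xi)f(e^{-s}a+\xi'),$$

where $(\xi,\xi')$ is a centred Gaussian pair with variances $q(t),q(s)$ and covariance $x$. We usually omit the subscripts. Differentiating in $x$ replaces both factors $f$ by $f'$, so $0<F'\le g^2$.

Let $F^o$ and $F^e$ be the odd and even parts of $F$. With $z=1-2p$, put

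$$F^z(x)=(1-p)F(x)-pF(-x)=F^o(x)+zF^e(x),$$

$$(\mathcal KS)(t,s)=\int_0^t\!du\int_0^s\!du'\,e^{-(t-u)-(s-u')}S(u,u').$$

The DMFT equations are

$$\Delta=\mathcal KF(\Delta),\qquad Y=\mathcal KF^z(Y),\qquad \Gamma=e^{-t-s}+\mathcal K(W\Gamma),\quad W=F'(\Delta).\tag{4}$$

Here $Y$ is the covariance between the Gaussian fields of the two replicas. Products of kernels are always pointwise. The observables are

$$Q=e^{-t-s}\mathbb Ea^2+\Delta,\qquad Q_p=ze^{-2t}\mathbb Ea^2+Y(t,t),\qquad\chi^2=\Gamma(t,t).\tag{5}$$

Since $|f|\le1$, we have $q\le1$.

### B. Positivity

We use two kinds of positivity. The notation $X\ge0$ is pointwise, and PSD means that the symmetric kernel $X$ is positive semidefinite.

Mehler's expansion reads

$$F_{ts}(x)=\sum_{n\ge0}\alpha_n(t,s)x^n,\qquad\alpha_n(t,s)=\frac1{n!}\mathbb E_a[b_n(t)b_n(s)],\tag{6}$$

with $b_n(t)=\mathbb E_\xi f^{(n)}(e^{-t}a+\xi(t))$. Each $\alpha_n$ is PSD. Also,

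$$4F^e=\mathbb E\,[f(e^{-t}a+\xi)+f(e^{-t}a-\xi)]\,[f(e^{-s}a+\xi')+f(e^{-s}a-\xi')].$$

Both brackets have the sign of $a$, because $f$ is odd and increasing. Together with $f'\le g$ this gives

$$0\le F^e\le g^2e^{-t-s}\,\mathbb Ea^2.\tag{7}$$

**Lemma 1.** *For $z\in[0,1]$, the kernels $Y$ and $D=\Delta-Y$ are nonnegative and PSD. They depend continuously on $z$, with $Y=0$ at $z=0$ and $D=0$ at $z=1$. Moreover $D=\mathcal KS_D$, where, with $B=\sup|f''|^2$,*

$$S_D\ge(1-z)F^e(\Delta)\ge0,\qquad S_D\ge(W-BD)D.\tag{8}$$

*Proof.* Keep the function $q$ in $F$ fixed and iterate $Y_{j+1}=\mathcal KF^z(Y_j)$ from $Y_0=0$. Then

$$\Delta-Y_{j+1}=\mathcal K\big[F(\Delta)-F(Y_j)+(1-z)F^e(Y_j)\big].$$

If $Y_j$ and $\Delta-Y_j$ are PSD, so are $Y_j^n$ and $\Delta^n-Y_j^n$, by Schur's product theorem. By (6), $Y_{j+1}$ and $\Delta-Y_{j+1}$ are then PSD. In particular the iterates stay in the domain of $F$.

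The equation is of Volterra type and $F^z$ is Lipschitz. The iterates therefore converge to its unique solution, which is continuous in $z$. This solution is $0$ for $z=0$ and $\Delta$ for $z=1$.

Since $F^z$ is increasing and $F^z(0)\ge0$, all iterates are nonnegative. Hence $Y\ge0$ and $\Delta\ge0$. Since $F^z\le F$, induction gives $Y_j\le\Delta$. Finally, $S_D=F(\Delta)-F^z(Y)$ is at least $F(\Delta)-F^z(\Delta)$ and at least $F(\Delta)-F(Y)$. With $|F''|\le B$ this gives (8). ∎

For $X=\Delta$ or $X=Y$, introduce the secant kernel

$$k[X]=\frac{F^o(X)}X=\frac12\int_{-1}^1F'(rX)\,dr=\sum_{n\ \rm odd}\alpha_nX^{n-1}.$$

Like $W$, it is continuous, PSD and lies in $(0,g^2]$. We can then write

$$Y=\mathcal K\big(k[Y]\,Y+zF^e(Y)\big),\tag{9}$$

and the case $z=1$ is the equation for $\Delta$. The last term is PSD, and it is exponentially small by (7).

Thus $\Gamma$, $\Delta$ and $Y$ solve linear equations of one type, with kernels $W$, $k[\Delta]$ and $k[Y]$. We shall see that $\Delta$ neither grows nor decays on the diagonal, and that the three kernels are ordered. The main task is to show that their growth rates are *strictly* ordered, although their dependence on time is unknown.

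## III. Growth in Linear Two-Time Equations

For a bounded kernel $k\ge0$, set $G_0=1$ and

$$G_m(s,t)=\int_{s<u_1<\dots<u_m<t}\ \int_{s<u_1'<\dots<u_m'<t}\ \prod_{i=1}^mk(u_i,u_i')\,du\,du',$$

$$Z^k(s,t)=e^{-2(t-s)}\sum_mG_m(s,t),\qquad R^k(s,t)=e^{-(t-s)}\sum_m\sqrt{G_m(s,t)}.$$

Iterating (4) gives $\chi^2(t)=Z^W(0,t)$. For a product kernel $k=b(u)b(u')$,

$$Z^k(s,t)=e^{-2(t-s)}I_0\Big(2\int_s^tb\Big),\tag{10}$$

where the Bessel function obeys $I_0(x)\le e^x$ and $\ln I_0(x)\sim x$. Since $W\le g^2$, it follows that $\overline\lambda\le g-1$. The condition $g>1$ in Theorem 1 is therefore sharp.

For fixed $L$, the quantity $Z^k(s,s+L)$ is Lipschitz in $k$ on bounded sets for the supremum norm, uniformly in $s$. Errors in $k$ that vanish at late times can thus be neglected on windows of fixed length.

### A. Lower bounds

**Lemma 2.** *(a) $Z^k$ increases with $k$, and $Z^k(s,t)\ge Z^k(s,u)Z^k(u,t)$ for $s\le u\le t$.*

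*(b) Let $X=\mathcal KS$ with $S\ge0$, and let $x(t)=X(t,t)$. Then $X(t,t')\ge e^{-(t-s)-(t'-s)}x(s)$ for $t,t'\ge s$. If also $S\ge kX$ on $[s,t]^2$, then $x(t)\ge Z^k(s,t)\,x(s)$.*

*(c) For such an $X$, let $x\le1$ and $\delta\le1$. Suppose that $x(s+L)\ge2x(s)$ whenever $s\ge t_0$ and $x\le\delta$ on $[s,s+L]$. Then, for $s\ge t_0$,*

$$x(t)\ge\delta e^{-4L}\quad\text{for all}\quad t\ge s+L+L\log_2\frac1{x(s)}.$$

*Proof.* (a) Keep only the configurations in which $u_i$ and $u_i'$ lie on the same side of $u$ for every $i$.

(b) The function $\hat X=e^{u+u'}X$ increases in each argument, which is the first claim. For the second, iterate the inequality $\hat X(u,u')\ge\hat X(s,s)+\int_s^u\!\int_s^{u'}k\hat X$.

(c) If $x$ exceeds $\delta$ somewhere in the window, then $x(s+L)\ge\delta e^{-2L}$ by (b). Hence $x(s+jL)\ge\min\{2^jx(s),\delta e^{-2L}\}$ for all $j$. An incomplete last window costs at most a factor $e^{-2L}$. ∎

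### B. Upper bounds

**Lemma 3.** *Let $k$ be continuous and PSD, with $0\le k\le g^2$, and put $A=8eg$.*

*(a) $R^k(s,t)\le R^k(s,u)R^k(u,t)$, and $R^k(s,t)\le e^{(g-1)(t-s)}$.*

*(b) $Z^k(s,t)\le R^k(s,t)^2\le A(1+t-s)Z^k(s,t)$.*

*(c) If $X=\mathcal K(kX+H)$, with $X$ and $H$ continuous and PSD, then*

$$\sqrt{X(t,t)}\le R^k(s,t)\sqrt{X(s,s)}+\int_s^tR^k(r,t)\sqrt{H(r,r)}\,dr .$$

*Proof.* Write $k(u,u')=(\kappa_u,\kappa_{u'})$ with $\kappa_u$ in a Hilbert space. Then $G_m=\|\Omega_m\|^2$, where

$$\Omega_m(s,t)=\int_{s<u_1<\dots<u_m<t}\kappa_{u_m}\otimes\dots\otimes\kappa_{u_1}\,du,\qquad\|\Omega_m\|\le\frac{g^m(t-s)^m}{m!}.$$

Splitting the integral at $u$ gives Chen's identity, $\Omega_m(s,t)=\sum_j\Omega_j(u,t)\otimes\Omega_{m-j}(s,u)$. Part (a) follows by taking norms.

For (b), the terms with $m>2eg(t-s)$ satisfy $\sqrt{G_m}\le2^{-m}$, so their sum is at most $1=G_0$. Apply the Cauchy–Schwarz inequality to the other terms, of which there are at most $1+2eg(t-s)$.

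For (c), write $X(u,u')=(x_u,x_{u'})$ and $H(u,u')=(\eta_u,\eta_{u'})$. The vectors

$$\tilde x_u=\int_0^ue^{-(u-r)}\big[(\kappa_r\otimes x_r)\oplus\eta_r\big]\,dr$$

have Gram kernel $\mathcal K(kX+H)=X$. Hence there is a linear contraction $V$ with $V\tilde x_u=x_u$ for all $u$, and

$$e^tx_t=e^sx_s+\int_s^te^r\,V\big[(\kappa_r\otimes x_r)\oplus\eta_r\big]\,dr.$$

Iterate this equation. The term of order $m$ that contains $x_s$ is the image of $e^s\Omega_m(s,t)\otimes x_s$ under a composition of contractions. Its norm is at most $e^s\sqrt{G_m(s,t)}\,\|x_s\|$. The terms that contain $\eta_r$ are bounded in the same way, with $G_m(r,t)$. Summing over $m$ gives (c). ∎

### C. Strict increase of the growth rate

Let $\mathbf 1$ denote the indicator of the strip $|u-u'|\le1$. The next lemma shows that any uniform increase of the kernel on this strip raises the growth rate.

**Lemma 4.** *Let $k$ be as in Lemma 3, let $n$ be a positive integer, and suppose $k'\ge k+\epsilon\mathbf 1$ on $[s,s+n]^2$ with $\epsilon>0$. There are $c_0,\gamma>0$, depending only on $g$ and $\epsilon$, such that*

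$$Z^{k'}(s,s+n)\ge c_0e^{\gamma n}R^k(s,s+n)^2.$$

*Proof.* Take $s=0$ and call $[j-1,j]$ the $j$-th block. Replace every factor $k'$ in $Z^{k'}$ by $k+\epsilon\mathbf 1$ and expand the product.

Fix integers $0=j_0<j_1<\dots<j_r=n$. Retain the configurations with the following two properties:

- Each block $j_i$ with $i\ge1$ contains one pair $(u_l,u_l')$ carrying the factor $\epsilon$, and no other integration time.
- All other pairs carry the factor $k$.

Both sequences of times are ordered, so each remaining pair has both of its times in one gap $(j_{i-1},j_i-1)$. Different choices of the $j_i$ retain disjoint sets of nonnegative terms. Therefore

$$Z^{k'}(0,n)\ge\sum_{\{j_i\}}\prod_{i=1}^r\epsilon e^{-2}Z^k(j_{i-1},j_i-1).$$

Put $\ell_i=j_i-j_{i-1}$. By Lemma 3(a,b), the $i$-th factor is at least $(b/\ell_i)R^k(j_{i-1},j_i)^2$, where $b=\epsilon e^{-2g}/A$. Using Lemma 3(a) again,

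$$Z^{k'}(0,n)\ge R^k(0,n)^2\,U_n,\qquad U_n=\sum_{\ell=1}^n\frac b\ell\,U_{n-\ell},\quad U_0=1.$$

The harmonic series diverges, so there are $\ell_0$ and $\gamma>0$ with $\sum_{\ell\le\ell_0}(b/\ell)e^{-\gamma\ell}=1$. Induction gives $U_n\ge c_0e^{\gamma n}$, with $c_0=\min_{n\le\ell_0}U_ne^{-\gamma n}>0$. ∎

## IV. Maximum Lyapunov Exponent

From now on $g>1$. In this section and the next, $o(1)$ denotes a quantity that tends to zero as the earliest time involved tends to infinity, uniformly in $z$.

### A. Persistence of the activity

The kernel $F(\Delta)$ is continuous and nonnegative, and it equals $\mathbb Ef(a)^2>0$ at $t=s=0$. Hence $q(t)>0$ for $t>0$.

Let $b=(1+g)/2$. Since $f'(0)=g$, there is $\delta>0$, depending only on $f$, such that $F'_{uu'}\ge b^2$ whenever $u,u'$ are large and $q(u),q(u')\le\delta$. In that case $F(\Delta)\ge b^2\Delta$.

Choose $L_0$ with $e^{-2L_0}I_0(2bL_0)\ge2$. Equation (10) and Lemma 2(b,c) give $q(t)\ge q_-:=\delta e^{-4L_0}$ at late times.

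Lemma 2(b), and Lemma 3(c) applied to (9), now express the marginality of $k[\Delta]$. For large $s$, all $t\ge s$ and fixed $L$,

$$Z^{k[\Delta]}(s,t)\le1/q_-,\qquad R^{k[\Delta]}(s,s+L)^2\ge q_--o(1).\tag{11}$$

### B. Positivity of the exponent

Let $\bar F$ be the function $F$ with $a$ set to zero and the same variances. It is odd, and $F'=\bar F'+o(1)$. Hence

$$W=\bar F'(\Delta)+o(1),\qquad k[X]=\bar F(X)/X+o(1).$$

For $0<x<\sqrt{q(u)q(u')}$, let $P$ be the density of the Gaussian pair. Since $f''$ is odd,

$$\bar F''(x)=2\int_0^\infty\!\!\int_0^\infty f''(r)f''(r')\,[P(r,r')-P(r,-r')]\,dr\,dr'>0.$$

Thus $\bar F'(x)>\bar F(x)/x$ for $x>0$, and $\bar F(x)/x$ is strictly increasing there.

At late times the variances lie in $[q_-,1]$, and Lemma 2(b) gives $\Delta\ge q_-/e$ on the strip. By compactness there is $\epsilon>0$ such that

$$W+o(1)\ge k[\Delta]+\epsilon\mathbf 1.$$

Choose an integer $L$ with $c_0e^{\gamma L}q_-\ge4$. Lemma 4 and (11) give

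$$Z^W(s,s+L)\ge3\quad\text{for all large }s.\tag{12}$$

By Lemma 2(a), $\underline\lambda\ge(\ln3)/(2L)$. This proves Theorem 1(a).

Lemmas 2(a) and 3(a,b) also show that $\underline\lambda$ and $\overline\lambda$ can be computed from $Z^W(s,t)$ with any fixed $s$. We use this for upper bounds below.

### C. A variational bound

Choose times $T_j\to\infty$ along which the growth rate tends to $\underline\lambda$. For a bounded function $\psi$, let $\langle\psi\rangle$ be the limit of $T_j^{-1}\int_1^{T_j}\psi$ along a fixed free ultrafilter. This average is linear, positive and invariant under time shifts.

The kernel $W$ is Lipschitz and bounded away from zero. Define its geometric mean

$$\bar W(\tau)=\exp\big\langle\ln W(\cdot+|\tau|,\cdot)\big\rangle.$$

**Lemma 5.** $\underline\lambda\ge-1+\sqrt{\mathcal E[\bar W]}$.

*Proof.* Cut $[0,T]$ into windows of length $\ell$, apply Lemma 2(a), and average over the position of the first cut. This gives

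$$\ln Z^W(0,T)\ge\frac1\ell\int_0^{T-\ell}\ln Z^W(u,u+\ell)\,du-4\ell.$$

By Hölder's inequality, $\ln Z^k$ is convex in $\ln k$. Jensen's inequality therefore yields $2\underline\lambda\ge\ell^{-1}\ln Z^{\bar W}(0,\ell)$ for every $\ell$.

Let $\mu^2>0$ be the top Dirichlet eigenvalue of $\partial_\tau^2+\bar W$ on a large symmetric interval. Extend its positive eigenfunction $\varphi$ by zero. Then $(\mu^2-\partial_\tau^2)\varphi\le\bar W\varphi$ on the whole line. Convolving with $e^{-\mu|\tau|}/2\mu$ shows that $X=e^{\mu(u+u')}\varphi(u-u')$ obeys

$$X(u,u')\le\int_{-\infty}^u\int_{-\infty}^{u'}\bar WX.\tag{13}$$

Since $\varphi$ has compact support, the part of the integral outside the positive quadrant is bounded by a constant. Iteration then gives $Z^{\bar W}(0,\ell)\ge{\rm const}\cdot e^{2(\mu-1)\ell}$. Let $\ell\to\infty$, and then enlarge the interval, so that $\mu^2\to\mathcal E[\bar W]$. ∎

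## V. Two Replicas and Solution Selection

### A. Decorrelation of the replicas

Write $y(t)=Y(t,t)$ and $d(t)=D(t,t)$, so that $y+d=q$. We first show that $d$ grows to a fixed size, and then that this forces $y$ to vanish.

*Separation.* By (12), there is $\delta_0\in(0,1]$ such that the kernel $\max\{W-B\delta_0,0\}$ has $Z(s,s+L)\ge2$ for large $s$. Suppose $d\le\delta_0$ on $[s,s+L]$. Since $D$ is PSD, $D\le\delta_0$ on the whole square. Then (8) and Lemma 2(b) give $d(s+L)\ge2d(s)$. By Lemma 2(c),

$$d(t)\ge\delta_1:=\delta_0e^{-4L}\quad\text{for}\quad t\ge s_*:=s+L+L\log_2\frac1{d(s)}.\tag{14}$$

*Loss of overlap.* After time $s_*$, Lemma 2(b) gives $D\ge\delta_1/e$ on the strip. The function $\bar F(x)/x$ is strictly increasing, so compactness provides $\epsilon'>0$, independent of $z$, with

$$k[\Delta]+o(1)\ge k[Y]+\epsilon'\mathbf 1.$$

By Lemma 4 and the first inequality in (11), there is an integer $L'$ such that $R^{k[Y]}(u,u+L')\le\frac12$ for all $u\ge s_*$, provided $s$ is large. Lemma 3(c), with (7) and (9), gives

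$$\sqrt{y(u+L')}\le\tfrac12\sqrt{y(u)}+Ce^{-u}.$$

The same lemma controls intermediate times. Therefore $y(t)\le Ce^{-c(t-s_*)}$ for $t\ge s_*$. With $C\ge1$ this also holds for $t<s_*$, because $y\le1$.

Inserting (14), we obtain a time $t_1>0$ such that, for every $z\in[0,1)$,

$$y(t)\le C\,d(s)^{-\nu}e^{-c(t-s)},\qquad t\ge s\ge t_1,\qquad\nu=cL/\ln2.\tag{15}$$

By (8), $d(t_1)\ge2p\,[\mathcal KF^e(\Delta)](t_1,t_1)$. The last factor is positive and independent of $p$. Equations (5) and (15) now prove Theorem 1(b).

### B. Decay of the autocorrelation

The second replica also controls the memory of the first. We tune $z$ so that the replicas are still close at time $s$ but have decorrelated by time $t$.

Fix $t\ge s\ge t_1$ and set $\delta=q_-e^{-c(t-s)/(1+\nu)}$. As $z$ goes from $0$ to $1$, $d(s)$ moves continuously from $q(s)$ to $0$. Choose $z$ with $d(s)=\delta$. Then (15) gives $y(t)\le C\delta$. Both $Y$ and $D$ are PSD, so

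$$\Delta(t,s)=Y(t,s)+D(t,s)\le\sqrt{y(t)y(s)}+\sqrt{d(t)d(s)}\le C\sqrt\delta .$$

This decays exponentially in $t-s$. For $s<t_1$ we use $\Delta(t,s)\le e^{t_1}\Delta(t,t_1)$, which holds because $e^s\Delta(t,s)$ increases with $s$. After decreasing $c$, this and Section IV A prove Theorem 1(c).

In particular, the states at two late and distant times stay a fixed positive distance apart. The limiting dynamics cannot approach a fixed point, a periodic orbit or a quasiperiodic orbit.

### C. Selection of the stationary solution

Suppose that $q(t)\to q_\infty$, so that $q_\infty\ge q_-$. The shifted kernels $\Delta(t+u,t+u')$ are uniformly Lipschitz. Any limit $X$ of them as $t\to\infty$ is symmetric, has diagonal $q_\infty$, and satisfies

$$e^{u+u'}X(u,u')=\int_{-\infty}^u\!dr\int_{-\infty}^{u'}\!dr'\,e^{r+r'}\bar F(X(r,r')),\tag{16}$$

with both variances in $\bar F$ equal to $q_\infty$. For $u>u'$ it follows that

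$$2e^{u+u'}X(u,u')=(e^{2u}+e^{2u'})q_\infty-\iint_{[u',u]^2}e^{r+r'}\bar F(X).$$

Let $m(\ell)$ be the supremum, over $|u-u'|\le\ell$, of the absolute difference between $X$ and one of its time translates. The last identity gives $m(\ell)\le g^2\ell e^\ell\int_0^\ell m$. By Gronwall's inequality $m=0$, so $X$ depends only on $\tau=u-u'$.

Equation (16) now reduces to the stationary equation of Refs. [1,2],

$$X''=X-\bar F(X),\qquad X(0)=q_\infty,\quad X'(0)=0.$$

By Theorem 1(c), $X$ decays. Conservation of energy then requires

$$\tfrac12q_\infty^2=\int_0^{q_\infty}\bar F={\rm Var}\,\Phi(\sqrt{q_\infty}\,\zeta),$$

where $\Phi'=f$ and $\zeta$ is a standard Gaussian. This equation has at most one positive root. Indeed, with $\zeta'$ an independent copy of $\zeta$,

$$\frac{{\rm Var}\,\Phi(\sqrt q\,\zeta)}{q^2}=\frac12\,\mathbb E\Big(\int_{|\zeta'|}^{|\zeta|}\frac{f(\sqrt q\,r)}{\sqrt q}\,dr\Big)^2,$$

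which is strictly decreasing in $q$ by concavity. Hence $X=\Delta_*$. Theorem 1(c) makes the convergence uniform in $\tau$, and so $W(u,u')=W_*(u-u')+o(1)$.

Lemma 5 now gives $\underline\lambda\ge\lambda_*$. For the reverse inequality, note that $W_*(\tau)>W_*(\infty)$. An attractive potential in one dimension has a bound state, so the supremum in (3) is attained at a positive $\varphi$.

For $\epsilon>0$ take $\mu^2=\mathcal E[W_*]+\epsilon$. Then (13) holds with equality for the kernel $W_*+\epsilon$. The iteration in Lemma 2(b) gives $Z^{W_*+\epsilon}(s,t)\le e^{2(\mu-1)(t-s)}$. Letting $\epsilon\to0$ yields $\overline\lambda\le\lambda_*$, which proves Theorem 2.

## VI. Explicit Bounds for the Exponent

Here $\phi=\tanh$, and we no longer assume that $q$ converges. Let $v(t)=\mathbb E\dot\xi(t)^2$. The process $\dot\xi+\xi$ has covariance $F(\Delta)$, so

$$v+\dot q+q=F_{tt}(q).\tag{17}$$

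Terms that vanish as $t\to\infty$ do not affect the averages $\langle\cdot\rangle$, and we omit them.

### A. Limit $g\to1^+$

Put $\sigma=g-1$. By (17), $\dot q\le\mathbb Ef(\sqrt q\,\zeta)^2-q$. The ratio

$$\mathbb Ef(\sqrt q\,\zeta)^2/q=g^2-2g^4q+O(q^2)$$

is strictly decreasing in $q$. Hence $q\le\sigma+O(\sigma^2)$ at late times.

Let $\beta(t)=\mathbb Ef'(\xi(t))=1+\sigma-q(t)+O(\sigma^2)$. Since $\bar F''(0)=0$ and $\bar F'''=4+O(\sigma)$, Taylor's formula gives

$$W=\beta(t)\beta(s)+2\Delta^2+O(\sigma^3),\qquad k[\Delta]=\beta(t)\beta(s)+\tfrac23\Delta^2+O(\sigma^3).\tag{18}$$

By convexity, $\bar F(\Delta)/\Delta\ge\beta(t)\beta(s)$. Equations (10) and (11) therefore force $\langle\beta\rangle\le1$, that is, $\langle q\rangle\ge\sigma-O(\sigma^2)$. Combined with the upper bound on $q$, this gives

$$\langle|q-\sigma|\rangle=O(\sigma^2),\qquad\langle(\beta-1)^2\rangle=O(\sigma^3).\tag{19}$$

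Divide (17) by $q$ and average. The term $\dot q/q$ drops out because $\ln q$ is bounded at late times, and we find

$$w^2:=\langle v/q\rangle=2\langle\ln\beta\rangle+\tfrac23\sigma^2+O(\sigma^3).\tag{20}$$

Write $\Delta(t+\tau,t)=\sqrt{q(t+\tau)q(t)}\cos\theta$ with $\theta\in[0,\pi/2]$. The unit vector $\xi/\sqrt q$ moves in $L^2$ with speed at most $\sqrt{v/q}$. Hence $\langle\theta^2\rangle\le w^2\tau^2$. The function $\cos^2\sqrt r$ is convex and decreasing on $[0,\pi^2/4]$, so $\langle\cos^2\theta\rangle\ge\cos^2w\tau$ for $w|\tau|\le\pi/2$. On this interval, (18)–(20) give

$$\bar W(\tau)\ge1+\langle\ln W\rangle\ge1+w^2-\tfrac23\sigma^2+2\sigma^2\cos^2w\tau-O(\sigma^3).$$

Use the trial function $\cos w\tau$ on the same interval. If $w=0$, use $\cos w'\tau$ and let $w'\to0$. The unknown $w^2$ cancels against the kinetic term, and $\int\cos^4/\int\cos^2=\frac34$. Therefore

$$\mathcal E[\bar W]\ge1+\tfrac56\sigma^2-O(\sigma^3),\qquad\underline\lambda\ge\tfrac5{12}\sigma^2-O(\sigma^3).$$

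For the upper bound, (18) gives $W\le(1+\epsilon)k[\Delta]$ at late times, with $\epsilon=\frac43\sigma^2+O(\sigma^3)$. For $0<\vartheta<1$, Hölder's inequality in the sum over $m$ yields

$$Z^W\le\big(Z^{k[\Delta]}\big)^{1-\vartheta}\big(Z^{k_1}\big)^\vartheta,\qquad k_1=(1+\epsilon)^{1/\vartheta}g^2.$$

By (10) and (11), $\overline\lambda\le\vartheta\,[g(1+\epsilon)^{1/(2\vartheta)}-1]$. The choice $\vartheta=\sigma^{3/2}$ gives $\overline\lambda\le\frac23\sigma^2+O(\sigma^{5/2})$.

### B. Limit $g\to\infty$

In this subsection $o(1)$ refers to $g\to\infty$. Let $\Sigma$ be the covariance matrix of $(\xi(t+\tau),\xi(t))$, and put $\epsilon=g^{-2}\ln g$.

The product $f'(r)f'(r')$ is a positive mixture of indicators of centred rectangles. By Anderson's inequality [18], adding an independent Gaussian vector cannot increase the centred Gaussian measure of a symmetric convex set. We therefore obtain a lower bound on $W$ by replacing $\Sigma$ with $\Sigma+\epsilon I$.

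The function $f'/2$ is the density of $\rho/g$, where $\rho$ has density $\frac12\,{\rm sech}^2$. With $\rho'$ an independent copy of $\rho$,

$$W\ge\frac2\pi\,\frac{\mathbb E\,e^{-(\rho^2+\rho'^2)/(2\ln g)}}{\sqrt{\det(\Sigma+\epsilon I)}}=\frac2\pi\,\frac{1-o(1)}{\sqrt{\det(\Sigma+\epsilon I)}}.$$

Hadamard's inequality gives

$$\det(\Sigma+\epsilon I)\le(q(t)+\epsilon)\big(\mathbb E[\xi(t+\tau)-\xi(t)]^2+2\epsilon\big).$$

By (17), $\langle q\rangle+\langle v\rangle\le1$. Concavity of the logarithm then gives

$$\exp\langle\ln\det(\Sigma+\epsilon I)\rangle\le(\langle q\rangle+\epsilon)(\langle v\rangle\tau^2+2\epsilon)\le\tfrac14(1+\epsilon)^2(\tau^2+8\epsilon).$$

Hence $\bar W(\tau)\ge(\frac4\pi-o(1))(\tau^2+8\epsilon)^{-1/2}$. The trial function $e^{-\mu|\tau|}$ with $\mu=\frac4\pi\ln g$ gives

$$\mathcal E[\bar W]\ge2\mu\big(\tfrac4\pi-o(1)\big)\ln g-\mu^2=(1-o(1))\mu^2.$$

Lemma 5 completes the proof of Theorem 3.

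## VII. Discussion

We have replaced the linear selection argument of Ref. [2] by a global result on the initial value problem. For every $g>1$ the activity persists, infinitesimal perturbations grow exponentially, and the network loses its correlation both with a perturbed replica and with its own past.

The mechanism is the convexity of the map from field covariance to activity covariance. The activity is propagated by a secant of this map and is marginal. A perturbation is propagated by the tangent, which is steeper, and the overlap of two replicas by a lower secant. Lemma 4 turns these comparisons into strict inequalities between growth rates without using time translation invariance.

The results have three limits. First, we have not proved that $Q(t,t)$ converges, so a chaotic state with a persistently modulated variance is not excluded. By Theorem 2, this scalar convergence is all that is still needed to recover $\Delta_*$ and $\lambda_*$. Second, $N\to\infty$ is taken before $t\to\infty$, as in Refs. [1,2], and nothing is claimed about the eventual attractor of a fixed finite network. Third, the proofs require an odd sigmoid that is concave on the positive axis, and initial states that are independent of the couplings.

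## Appendix: The limit $N\to\infty$

We use the following case of Theorem 5.4 of Ref. [19]. Let $J^0$ have independent $\mathcal N(0,1/N)$ entries. Let $\omega_i$ be independent standard Gaussian vectors of fixed dimension, independent of $J^0$. Define finitely many vectors by

$$y^l_i=\sum_jJ^0_{ij}\,\psi_l(\omega_j,y_j^1,\dots,y_j^{l-1}),$$

with $\psi_l$ measurable and polynomially bounded. Then, for every such test function $\psi$, almost surely

$$\frac1N\sum_i\psi(\omega_i,y_i)\to\mathbb E\,\psi(\omega,y).$$

Here $y$ is a centred Gaussian vector independent of $\omega$, with $\mathbb Ey^ly^m=\mathbb E\psi_l\psi_m$.

Obtain $J^0$ by adding a Gaussian diagonal to $J$. In operator norm, $\|J-J^0\|\to0$ in probability, and $\|J\|,\|J^0\|\le3$ with probability tending to one.

Let $x(t)$ solve the linearisation of (1) from an independent standard Gaussian vector, and write $\|x\|_r^r=N^{-1}\sum_i|x_i|^r$. Given $J$ and $h(0)$, the mean of $\|x(t)\|_2^2$ is the normalised sum in (2), and its variance is at most $2e^{12gt}/N$. It therefore suffices to study $\|x(t)\|_2^2$.

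Let $[u]$ be $u$ rounded down to a multiple of $\delta$, and define

$$h^\delta(t)=e^{-t}h(0)+\int_0^te^{-(t-u)}J^0f(h^\delta([u]))\,du,$$

$$x^\delta(t)=e^{-t}x(0)+\int_0^te^{-(t-u)}J^0\big[f'(h^\delta([u]))\,x^\delta([u])\big]\,du.$$

Define $\tilde h^\delta$ in the same way. On a bounded time interval the quoted theorem applies, with $a$ and the random signs written as functions of $\omega$. The variable $a$ enters the $\psi_l$ only through the bounded functions $f$ and $f'$. In the overlaps, the term quadratic in $a$ is handled by the law of large numbers, and the terms linear in $a$ by truncation.

Induction over the time steps gives three facts about the limit:

1. The Gaussian fields of the two replicas have the same covariance, because $F$ is unchanged by $a\to-a$.
2. Their cross covariance is driven by $F^z$, because reversing $a$ in one factor turns $F(x)$ into $-F(-x)$.
3. The process $x^\delta$ is centred Gaussian and independent of $h^\delta$, because the cross covariances $\mathbb E[f(h^\delta(u))f'(h^\delta(u'))x^\delta(u')]$ vanish.

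These give the discretised form of (4) and (5).

On a bounded interval, Gronwall's inequality gives $\|h-h^\delta\|_2\le C\delta$, up to a term that vanishes as $N\to\infty$. The same holds for $\tilde h$. For $x$, the only additional error is

$$\big\|[f'(h)-f'(h^\delta)]\,x^\delta\big\|_2\le C\,\|h-h^\delta\|_2^{1/2}\,\|x^\delta\|_4 .$$

The last factor converges to a Gaussian moment that is bounded uniformly in $\delta$. Hence $\|x-x^\delta\|_2\le C\delta^{1/2}$ in the same sense.

The discretised covariances are therefore Cauchy as $\delta\to0$. Their limits are the limits in probability of the network observables, and by continuity they satisfy (4) and (5).
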